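\documentclass[a4paper]{amsart}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\bbD}{\mathbb D}
\newcommand{\dd}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\ol}{\overline}
\newcommand{\db}{\bar\partial}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\Gin}{\mathrm{Gin}}
\newcommand{\bM}{\mathbf M}
\newcommand{\bH}{\mathbf H}
\newcommand{\bG}{\mathbf G}
\newcommand{\bC}{\mathbf C}
\newcommand{\caE}{\mathcal E}
\newcommand{\caG}{\mathcal G}
\newcommand{\caK}{\mathcal K}
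\newcommand{\caO}{\mathcal O}
\newcommand{\caP}{\mathcal P}
\newcommand{\caS}{\mathcal S}
\newcommand{\caU}{\mathcal U}
\newcommand{\caV}{\mathcal V}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}

\title[Functional CLT with non-analytic test functions]{Functional CLT for non-Hermitian random matrices with non-analytic test functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60B20, 15B52}
\keywords{Functional calculus, central limit theorem, eigenvector overlaps}

\begin{document}

\begin{abstract}
Let $X$ be a large $N\times N$ matrix with independent, identically distributed complex entries that have a smooth density. For a Lipschitz function $f$, define $f(X)$ by diagonalizing $X$. We prove that for every bounded traceless matrix $A$, the statistic $\Tr f(X)A$ divided by $\sqrt{\log N}$ is asymptotically Gaussian. The variance is the product of $N^{-1}\Tr AA^*$ and $\pi^{-1}\int_{\bbD}(1-|z|^2)|\db f|^2$. The result includes the edge of the spectrum, and it extends to all mesoscopic scales in the bulk. The proof also shows that the mean off-diagonal eigenvector overlap, computed by Chalker and Mehlig for the Ginibre ensemble, is universal at mesoscopic and macroscopic distances.
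\end{abstract}

\maketitle

\section{Introduction}

A large non-Hermitian random matrix has rigid eigenvalues and badly conditioned eigenvectors. Let $X$ be an $N\times N$ matrix with independent, identically distributed (i.i.d.) centered entries of variance $1/N$. Its eigenvalues $\sigma_i$ fill the unit disk $\bbD$ so evenly that $\sum_if(\sigma_i)$ has fluctuations of order one for smooth $f$. In contrast, the spectral projections $\Pi_i$ have norms of order $\sqrt N$. Both features enter the functional statistic
\begin{equation}\label{eq:def}
\Tr f(X)A=\sum_{i=1}^Nf(\sigma_i)\Tr\Pi_iA,\qquad f(X):=\sum_{i=1}^Nf(\sigma_i)\Pi_i,
\end{equation}
where $A$ is a bounded deterministic matrix. If the entries have a density, the spectrum is almost surely simple and \eqref{eq:def} makes sense for every function $f$.

Erd\H os and Ji \cite{EJ} proved a central limit theorem (CLT) for \eqref{eq:def} when $f$ is analytic near $\ol\bbD$. For traceless $A$ the variance is of order one and is given by a Hardy norm of $f$. They pointed out that this norm has no apparent extension to non-analytic functions, in particular to those that vanish on the unit circle. They also noted that analyticity confines the problem to the macroscopic scale. For Wigner matrices neither restriction is present \cite{CESfunc}.

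We determine the fluctuations without analyticity. They turn out to be of a larger order. Our main result, Theorem \ref{thm:main}, states that for Lipschitz $f$ and traceless $A$ the statistic \eqref{eq:def} is asymptotically Gaussian with variance
\begin{equation}\label{eq:intro}
\log N\cdot\frac{\Tr AA^*}{N}\cdot\frac1\pi\int_\bbD(1-|z|^2)\,|\db f(z)|^2\,\dd^2z .
\end{equation}
For a test function on the scale $N^{-\alpha}$, $0<\alpha<1/2$, the factor $\log N$ becomes $(1-2\alpha)\log N$. Thus the analytic functions are exactly those for which the leading term vanishes. To our knowledge the CLT is new even for Gaussian entries.

The logarithm comes from the overlaps $\caO_{ij}=\Tr\Pi_i\Pi_j^*$. For the Ginibre ensemble, Chalker and Mehlig \cite{CM} found that the mean of $\caO_{ij}$ decays like $N^{-1}|\sigma_i-\sigma_j|^{-4}$. As a consequence, every dyadic scale between $N^{-1/2}$ and $1$ contributes equally to \eqref{eq:intro}. This is also the main difficulty. The $N$ summands in \eqref{eq:def} are each of order one \cite{CK}, and they cancel almost completely. A limit law for finitely many eigenvectors cannot detect this cancellation, and any estimate that loses a factor $N^\epsilon$ exceeds the answer. Nor can the resolvent be regularized for free, since it has to be evaluated inside the spectrum.

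Our proof has two parts. We realize $X$, up to a negligible error, as the endpoint of a matrix Brownian motion and consider the martingale generated by \eqref{eq:def}. First we prove a CLT for the increment of this martingale over a range of times in which local laws apply. Then we bound the variance of the \emph{whole} statistic by \eqref{eq:intro}, with the exact constant. The increment already accounts for almost all of this variance, so orthogonality shows that the rest, including the microscopic scale, is negligible. The variance bound rests on an exact formula for the two-point function of the numbers $\Tr\Pi_iA$, in which two parity rules exhibit a cancellation of relative size $N^{-2}$.

We close with a short account of related work. CLTs for $A=I$ were proved in \cite{RS,RV,CES}, on mesoscopic scales in \cite{CESmeso}, and along the matrix Brownian motion in \cite{BCH}. The predictions of \cite{CM} for Ginibre overlaps were proved and refined in \cite{BD,Fy,CR}. For i.i.d.\ matrices, the size of $\caO_{ii}$ was found in \cite{CEHS,EJ2} and its law in \cite{Os}. Optimal upper bounds for off-diagonal overlaps were proved in \cite{CEX}, and finitely many eigenvectors were shown to be Gaussian in \cite{DYYY}. These results for i.i.d.\ matrices do not determine the mean of $\caO_{ij}$, which at macroscopic distance is $N$ times smaller than its typical size. Our exact formula is built on the method of Maltsev and Osman \cite{MO}, who combined the partial Schur decomposition, spherical integrals and a duality for determinants; see \cite{DYYY} for its use at separated eigenvalues. We also use the reverse heat flow of \cite{EPRSY}, moment matching as in \cite{TV}, and the two-resolvent local law of \cite{CEX}.

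Section \ref{sec:model} states the results. Section \ref{sec:outline} reduces the main theorem to the variance bound and the martingale CLT. The variance bound is proved in Sections \ref{sec:var} and \ref{sec:two}, and the martingale CLT in Section \ref{sec:mart}.

\subsection{Notational conventions}
We write $\br A$ for the normalized trace of a square matrix, $\mathring A=A-\br A$, and $\|A\|$, $\|A\|_\HS$ for the operator and Hilbert--Schmidt norms. The vector of ones is $\mathbf 1$, and $Y_z:=Y-z$. The letter $Z$ denotes a complex Ginibre matrix with entries of variance $1/N$, and $\mathfrak g$ a standard complex Gaussian variable; both are independent of everything else. An event has \emph{very high probability} if its probability exceeds $1-N^{-D}$ for every fixed $D$ and large $N$. We write $a\prec b$ if, for every $\epsilon>0$, $|a|\le N^\epsilon b$ with very high probability, and $a\lesssim b$ if $a\le Cb$. Constants $c,C>0$ never depend on $N$ or $A$.

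\section{Model and results}\label{sec:model}

\begin{defn}\label{def:X}
Let $\chi$ be a complex random variable such that
\begin{itemize}
\item $\E\chi=\E\chi^2=0$, $\E|\chi|^2=1$, and all moments of $\chi$ are finite;
\item $\chi$ has a density $\rho\in C^\infty(\C)$, and each partial derivative of $\rho$, of any order, has the form $\psi\rho$ with $\E|\psi(\chi)|^p<\infty$ for all $p$.
\end{itemize}
The matrix $X$ has i.i.d.\ entries distributed as $N^{-1/2}\chi$.
\end{defn}

The second condition holds, for instance, if $\rho=e^{-V}$ and all derivatives of $V$ grow at most polynomially.

\begin{defn}\label{def:f}
Fix $\alpha\in[0,1/2)$ and $z_0\in\bbD$, with $z_0=0$ if $\alpha=0$. For $f:\C\to\C$ put
\[
f_N(z):=f(N^\alpha(z-z_0)),\qquad L_N(f,A):=\Tr f_N(X)\mathring A .
\]
For Lipschitz functions $f,g$ let
\[
\caV(f,g):=\begin{cases}
\displaystyle\frac1\pi\int_\bbD(1-|z|^2)\,\db f\,\ol{\db g}\,\dd^2z,&\alpha=0,\\[3mm]
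\displaystyle\frac{(1-2\alpha)(1-|z_0|^2)}\pi\int_\C\db f\,\ol{\db g}\,\dd^2z,&\alpha>0.
\end{cases}
\]
\end{defn}

\begin{thm}\label{thm:main}
Let $f_1,\dots,f_m:\C\to\C$ be fixed compactly supported Lipschitz functions, and let $A_1,\dots,A_m$ be deterministic $N\times N$ matrices with $\|A_i\|\le1$. Then for every bounded continuous $F:\C^m\to\C$,
\begin{equation}\label{eq:main}
\E F\Big(\Big(\frac{L_N(f_i,A_i)}{\sqrt{\log N}}\Big)_{i\le m}\Big)-\E F\big((\xi(f_i,A_i))_{i\le m}\big)\longrightarrow0\qquad(N\to\infty),
\end{equation}
where $\xi$ is the centered complex Gaussian field with
\begin{equation}\label{eq:cov}
\E\,\xi(f,A)\ol{\xi(g,B)}=\br{\mathring A\mathring B^*}\,\caV(f,g),\qquad\E\,\xi(f,A)\xi(g,B)=0 .
\end{equation}
\end{thm}

\begin{rem}
For $\alpha=0$ compact support is no restriction, because $\|X\|\le3$ with very high probability. For smooth $f$ the tracial part $\br A\Tr f_N(X)$ has fluctuations of order one \cite{CES,CESmeso}, so the traceless part dominates the fluctuations of $\Tr f_N(X)A$ whenever the variance in \eqref{eq:cov} stays away from zero. Our proof uses that $\chi$ is complex and has a smooth density; real and discrete entries are not covered.
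\end{rem}

The theorem also gives the size of the matrix $f_N(X)$.

\begin{cor}\label{cor:LLN}
For compactly supported Lipschitz functions $f,g$ we have, in probability,
\[
\frac{\br{f_N(X)g_N(X)^*}}{\log N}=\frac1{N\log N}\sum_{i,j}f_N(\sigma_i)\ol{g_N(\sigma_j)}\,\caO_{ij}\longrightarrow\caV(f,g).
\]
\end{cor}

Our second theorem concerns the overlap correlation measure of Chalker and Mehlig,
\[
\caO_N(F):=\frac1N\,\E\sum_{i\ne j}F(\sigma_i,\sigma_j)\,\caO_{ij}.
\]
Write $\caO_N^\Gin$ for this measure when $X=Z$. Its density in the bulk is asymptotic to $-(1-z\bar w)/(\pi^2|z-w|^4)$; see \cite{BD} for mesoscopic and \cite{CR} for macroscopic distances.

\begin{thm}\label{thm:CM}
Fix $\delta,\nu,D>0$. For large $N$ and every measurable $F$ with $|F|\le1$ that is supported in $\{|z|,|w|\le1-\delta,\ |z-w|\ge N^{-1/2+\nu}\}$,
\[
|\caO_N(F)-\caO_N^\Gin(F)|\le N^{-\nu/2}\iint\frac{|F(z,w)|}{|z-w|^4}\,\dd^2z\,\dd^2w+N^{-D}.
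\]
\end{thm}

\subsection{White noise representation}
Let $\mathcal W$ be an $N\times N$ matrix of independent complex white noises on $\bbD$, each of intensity $1/N$. For $\alpha=0$ the field \eqref{eq:cov} is
\[
\xi(f,A)=\frac1{\sqrt\pi}\int_\bbD\sqrt{1-|z|^2}\;\db f(z)\,\Tr\big(\mathring A\,\mathcal W(\dd^2z)\big).
\]
In view of \eqref{eq:CP} below, the theorem says that the traceless part of $(X-z)^{-1}/\sqrt{\log N}$ behaves like a white noise in $z$ inside the spectrum.

\section{Outline of the proof}\label{sec:outline}

We write $L=L_N$ and take $A$ traceless unless stated otherwise. If $f$ vanishes at infinity and $\db f$ is bounded and compactly supported, then $f$ is the Cauchy transform of $\db f$, and so
\begin{equation}\label{eq:CP}
L(f,A)=\frac1\pi\int_\C\db f_N(z)\,\Tr(X-z)^{-1}A\,\dd^2z .
\end{equation}

Exceptional events will be discarded with two standard bounds. If the entries of $X$ are independent with densities bounded by $N^2$, then for $z\in\C$, $x>0$ and open $\Omega\subset\C$,
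\begin{equation}\label{eq:Wegner}
\mathbb P\big(\|(X-z)^{-1}\|\ge1/x\big)\le N^Cx^2,\qquad\E\sum_{\sigma_i\in\Omega}\|\Pi_i\|^2\le N^C|\Omega|,
\end{equation}
with an absolute constant $C$. Indeed, the least singular value is at least $N^{-1/2}$ times the least distance from a row to the span of the others. Each such distance is the modulus of a linear form in the row, with some coefficient of modulus at least $N^{-1/2}$. This gives the first bound. The second follows by Fatou's lemma, since the $x$-pseudospectrum near $\sigma_i$ has area $(1+o(1))\pi x^2\|\Pi_i\|^2$ as $x\to0$; see \cite{BKMS}.

We need Gaussian components of two different sizes. The first is exact up to a negligible error, and the second is only matched in moments.

\begin{lem}\label{lem:comp}
Fix $\epsilon,D>0$ and $k\ge2$, and let $t=N^{-\epsilon}$.
\begin{enumerate}
\item There is an $N$-dependent variable $\chi'$ with $\E\chi'=\E\chi'^2=0$ and $\E|\chi'|^2=1-t$, whose moments converge to those of $\chi$, such that the density of $\chi'+\sqrt t\,\mathfrak g$ is within $N^{-D}$ of $\rho$ in $L^1$ and in $L^\infty$.
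\item For every small enough fixed $t_0>0$ and large $N$, there is a uniformly bounded variable $\chi''$ such that $\chi'$ and $\chi''+\sqrt{2t_0}\,\mathfrak g$ have the same mixed moments up to order $k$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) As in \cite{EPRSY}, put $\rho_t=\sum_{j<l}(-t\Delta/4)^j\rho/j!$ with $l$ large. Taylor's formula gives $e^{t\Delta/4}\rho_t-\rho=O(t^l)$ in $L^1$ with any polynomial weight. We have $\rho_t=(1+t\psi)\rho$, where $\psi$ is bounded in every $L^p(\rho)$. By Markov's inequality the negative part of $\rho_t$ is $O(t^l)$ in the same norms. Normalize the positive part, and correct its mean and covariance by a real affine map within $O(t^l)$ of the identity. After convolution with the Gaussian, this correction costs $O(t^{l-1})$ in $L^1$. Both densities are $N^C$-Lipschitz, so closeness in $L^\infty$ follows for large $l$.

(2) The vector of moments of $\chi$ of orders $1,\dots,k$ lies in the interior of the convex hull of the moment vectors of point masses. Otherwise a nonzero polynomial would vanish at $\chi$ almost surely. Hence it lies in the interior of a polytope spanned by finitely many such vectors. Adding $\sqrt{2t_0}\,\mathfrak g$ acts on moment vectors by an affine map that tends to the identity as $t_0\to0$. So the preimage of the moment vector of $\chi'$ lies in the polytope.
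\end{proof}

Fix a small $\epsilon>0$, let $t=N^{-\epsilon}$, and let $Y$ have i.i.d.\ entries $N^{-1/2}\chi'$. The laws of $X$ and $Y+\sqrt tZ$ are within $N^{2-D}$ in total variation. For Theorem \ref{thm:main} we may therefore take
\begin{equation}\label{eq:BM}
X=X_t,\qquad X_r:=Y+N^{-1/2}B_r\quad(0\le r\le t),
\end{equation}
where the entries of $B_r$ are independent standard complex Brownian motions. Let $\mathcal F_r$ be the filtration of $X_r$, and define
\[
\caP S:=\E[S\,|\,\mathcal F_{t-\tau_1}]-\E[S\,|\,\mathcal F_{t-\tau_0}],\qquad\tau_1:=N^{-1+\epsilon},\quad\tau_0:=N^{-2\alpha-\epsilon}.
\]
This is an orthogonal projection in $L^2$, and it has norm at most $2$ in $L^1$. The next two propositions refer to the matrix \eqref{eq:BM}.

\begin{prop}\label{prop:var}
Let $f$ be real, Lipschitz and compactly supported. Uniformly over traceless $A$ with $\|A\|\lesssim1$,
\[
\E|L(f,A)|^2\le\big(\br{AA^*}\caV(f,f)+o(1)\big)\log N .
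\]
\end{prop}

\begin{prop}\label{prop:mart}
Let $f_1,\dots,f_m$ be Cauchy transforms of functions in $C_c^\infty(\bbD)$ if $\alpha=0$, or in $C_c^\infty(\C)$ if $\alpha>0$. Suppose that each $A_i$ satisfies
\begin{equation}\label{eq:Ared}
\|A\|\lesssim1,\qquad\Tr A=0,\qquad A\mathbf 1=A^*\mathbf 1=0 .
\end{equation}
Then \eqref{eq:main} holds with $L$ replaced by $\caP L$ and the covariance \eqref{eq:cov} multiplied by $1-2\epsilon/(1-2\alpha)$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By linearity we may take the $f_i$ real and the $A_i$ traceless. By Proposition \ref{prop:var} and approximation in $H^1$, we may take $f_i\in C_c^\infty(\C)$. We may also assume \eqref{eq:Ared}. Indeed, compress $A$ to $\mathbf 1^\perp$ and subtract a multiple of the projection onto $\mathbf 1^\perp$ to make it traceless. This changes $A$ by a traceless matrix of bounded Hilbert--Schmidt norm, which is negligible by Proposition \ref{prop:var}. Passing to subsequences, we assume that all $\br{A_iA_j^*}$ converge.

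We claim that the conclusion of Proposition \ref{prop:mart} holds for these $f_i$. Only $\alpha=0$ needs an argument. Split $\db f$ smoothly into parts $\varphi_{\rm in},\varphi_{\rm edge},\varphi_{\rm out}$ supported in $\bbD$, in a thin annulus around $\partial\bbD$, and outside $\ol\bbD$. Let $f_{\rm in}$ be the Cauchy transform of $\varphi_{\rm in}$. Let $f_{\rm edge}$ be that of $\varphi_{\rm edge}$, multiplied by a smooth cutoff that equals one on $2\bbD$. Then $\|\nabla f_{\rm edge}\|_{L^2(\bbD)}\lesssim\|\varphi_{\rm edge}\|_2$ by Plancherel's theorem. Proposition \ref{prop:var}, applied to real and imaginary parts, shows that $\limsup_N\E|\caP L(f_{\rm edge},A)|^2/\log N$ tends to zero with the width of the annulus.

The remainder $f_{\rm out}=f-f_{\rm in}-f_{\rm edge}$ is analytic near $\ol\bbD$. By \cite[Theorem 2.3]{EJ}, $L(f_{\rm out},A)$ has bounded second moment on an event of very high probability. Its $L^{3/2}$ norm is at most $N^C$ by \eqref{eq:CP} and \eqref{eq:Wegner}. Hence $\E|\caP L(f_{\rm out},A)|\lesssim1$. Letting the width of the annulus tend to zero proves the claim.

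The claim and Fatou's lemma bound $\E|\caP L(f_i,A_i)|^2$ from below. Together with Proposition \ref{prop:var} this gives
\[
\limsup_{N\to\infty}\frac{\E|L(f_i,A_i)-\caP L(f_i,A_i)|^2}{\log N}=\limsup_{N\to\infty}\frac{\E|L(f_i,A_i)|^2-\E|\caP L(f_i,A_i)|^2}{\log N}\le C\epsilon,
\]
with $C$ independent of $\epsilon$. For bounded Lipschitz $F$, the difference in \eqref{eq:main} for the original matrix is thus at most $C\sqrt\epsilon+o(1)$. Since $\epsilon$ is arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:LLN}]
Theorem \ref{thm:main} holds for all bounded sequences of matrices, hence uniformly in $A$. So we may take $A=Z$ and conclude that $L(f,Z)/\sqrt{\log N}$ tends to a complex Gaussian of variance $\caV(f,f)$. Given $X$, this variable is a complex Gaussian of variance $V_N=(\br{f_N(X)f_N(X)^*}+O(1))/\log N$. Comparing characteristic functions gives $\E e^{-\lambda V_N}\to e^{-\lambda\caV(f,f)}$ for all $\lambda>0$. Thus $V_N\to\caV(f,f)$ in probability, and polarization completes the proof.
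\end{proof}

\section{Proof of Proposition \ref{prop:var}}\label{sec:var}

Let $X=Y+\sqrt tZ$, with $Y$ deterministic for the moment. For $i\ne j$ let $T_{ij}$ be the restriction of $X$ to the range of $\Pi_i+\Pi_j$. Fix a large absolute constant $R$, and let $K_t(z,w;Y)$ be the density of the measure
\begin{equation}\label{eq:K}
\E\sum_{i\ne j}1(\|T_{ij}\|_\HS\le R)\,\Tr\Pi_iA\;\ol{\Tr\Pi_jA}\;\delta_{(\sigma_i,\sigma_j)} .
\end{equation}
It is supported in $|z|,|w|\le R$, and exchanging $z$ and $w$ conjugates it. By \eqref{eq:Wegner}, its $L^1$ norm is at most $N^C$ for every $Y$. We show in Section \ref{sec:formula} that for $\|Y\|\le3$, removing the indicator changes \eqref{eq:K} by at most $e^{-N}$ in total variation. Put $K^\Gin:=K_1(\cdot,\cdot\,;0)$ and $d:=|z-w|$.

\begin{prop}\label{prop:two}
Let $Y$ and $t$ be as in \eqref{eq:BM}, and let $A$ be bounded and traceless. Fix $D,\nu>0$ and then a small $\delta>0$. There are functions $\mathsf k$ and $\mathsf k^\Gin$ with
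\[
\|\E K_t(\cdot,\cdot\,;Y)-\mathsf k\|_{L^1}+\|K^\Gin-\mathsf k^\Gin\|_{L^1}\le N^{-D}
\]
such that, for large $N$ and with $C$ independent of $\delta$ and $\nu$,
\begin{align}
&|\mathsf k(z,w)|\le C_\delta\,(d^2+1/N)^{-2}&&\text{if }\min(|z|,|w|)\le1-\delta,\label{eq:bulk}\\
&\iint_{|z|,|w|>1-\delta}d^2\,|\mathsf k(z,w)|\,\dd^2z\,\dd^2w\le C\sqrt\delta\,\log N,\label{eq:edge}\\
&|\mathsf k(z,w)-\mathsf k^\Gin(z,w)|\le N^{-\nu/2}d^{-4}&&\text{if }\min(|z|,|w|)\le1-\delta,\ N^{-\frac12+\nu}\le d\le N^{-\nu}.\label{eq:univ}
\end{align}
The constant $C_\delta$ does not depend on $\nu$.
\end{prop}

We prove this in Section \ref{sec:two}.

\begin{proof}[Proof of Proposition \ref{prop:var}]
Since $\sum_j\Tr\Pi_jA=0$ and $f$ is real,
\[
|L(f,A)|^2=-\frac12\sum_{i\ne j}\big(f_N(\sigma_i)-f_N(\sigma_j)\big)^2\,\Tr\Pi_iA\;\ol{\Tr\Pi_jA}.
\]
The event $\|Y\|>3$ is negligible by \eqref{eq:Wegner}. Therefore
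\begin{equation}\label{eq:varint}
\E|L(f,A)|^2=-\frac12\iint\big(f_N(z)-f_N(w)\big)^2\,\mathsf k(z,w)\,\dd^2z\,\dd^2w+o(1).
\end{equation}
The region $|z|,|w|>1-\delta$ contributes $O(\sqrt\delta\log N)$ by \eqref{eq:edge} if $\alpha=0$, and nothing if $\alpha>0$. Elsewhere we use $\|f_N(\cdot+u)-f_N\|_2^2\lesssim\min(|u|^2,N^{-2\alpha})$. By \eqref{eq:bulk}, distances $d$ outside $[N^{-1/2+\nu},N^{-\alpha-\nu}]$ contribute at most $C_\delta(1+\nu\log N)$.

In the remaining region \eqref{eq:univ} lets us pass to the Ginibre ensemble. There, unitary invariance gives
\[
\E\big[\Tr\Pi_1A\;\ol{\Tr\Pi_2A}\,\big|\,\sigma_1,\sigma_2\big]=\frac{\Tr AA^*}{N^2-1}\Big(\E[\caO_{12}\,|\,\sigma_1,\sigma_2]-\frac1N\Big).
\]
Uniformly in this region, the two-point correlation function of the eigenvalues is $(1+o(1))N^2/\pi^2$, and \cite[Theorem 1.3]{BD} states that
\[
\E[\caO_{12}\,|\,\sigma_1=z,\sigma_2=w]=-(1+o(1))\frac{1-z\bar w}{Nd^4}.
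\]
So we may replace $-\mathsf k$ by $(\br{AA^*}(1-|z|^2)+o(1))/(\pi^2d^4)$. Now use $|f_N(z+u)-f_N(z)|^2\le\int_0^1|u\cdot\nabla f_N(z+\lambda u)|^2\dd\lambda$ and integrate over $u$ in polar coordinates. The contribution to \eqref{eq:varint} is at most
\[
\frac1{2\pi}\Big(\frac12-\alpha\Big)\log N\,\Big(\br{AA^*}\int_\bbD(1-|z|^2)|\nabla f_N|^2\dd^2z+o(1)\Big).
\]
Since $|\nabla f|^2=4|\db f|^2$, this equals $(\br{AA^*}\caV(f,f)+o(1))\log N$. Let $N\to\infty$, then $\nu\to0$, then $\delta\to0$.
\end{proof}

\section{Proof of Proposition \ref{prop:two} and Theorem \ref{thm:CM}}\label{sec:two}

\subsection{An exact formula}\label{sec:formula}
Let $Y$ be deterministic, let $A$ be any bounded matrix, and put $s=t/N$. For $U=(u_1,u_2)\in\C^{N\times2}$ with $U^*U=I$, let $U_\perp$ complete $U$ to a unitary matrix. Set
\[
T=\begin{pmatrix}z&\zeta\\0&w\end{pmatrix},\qquad\hat X=UTU^*+(Y+\sqrt tZ)U_\perp U_\perp^*,\qquad X'=U_\perp^*\hat XU_\perp .
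\]
Two steps of the partial Schur decomposition \cite{Fy,MO} give, for any $F\ge0$,
\begin{equation}\label{eq:Schur}
\E\sum_{i\ne j}F(X,\sigma_i,\sigma_j)=c_N\int d^2\,e^{-\|YU-UT\|_\HS^2/s}\,\E\big[|\det X'_z\det X'_w|^2F(\hat X,z,w)\big]\,\dd U\,\dd^2\zeta\,\dd^2z\,\dd^2w .
\end{equation}
Here $\dd U$ is the Haar probability measure and $c_N=\pi^{-3}s^{-2N}/((N-1)!\,(N-2)!)$.

Put $\kappa=\zeta/(z-w)$ and $\mathsf R_z=U_\perp(X'-z)^{-1}U_\perp^*$, and define
\[
r_1=u_1,\qquad l_1=u_1+\bar\kappa u_2,\qquad r_2=u_2-\kappa u_1,\qquad l_2=u_2 .
\]
The spectral projections of $\hat X$ at $z$ and $w$ are $r_1l_1^*(I-\hat X\mathsf R_z)$ and $r_2l_2^*(I-\hat X\mathsf R_w)$.

We can now justify the truncation in \eqref{eq:K}. The factor $d^2|\det X_z'\det X_w'|^2$ cancels all denominators in these projections. For $\|Y\|\le3$ and $\|T\|_\HS\ge R$, the integrand in \eqref{eq:Schur} with $F=|\Tr\Pi_iA\Tr\Pi_jA|$, including $c_N$, is therefore at most
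\[
(C\|T\|_\HS^2/t)^{2N+C}e^{-N\|T\|_\HS^2/(2t)}\le e^{-N\|T\|_\HS^2/4}.
\]
Its integral is less than $e^{-N}$.

The Gaussian block $U^*ZU_\perp$ is independent of $X'$. Averaging over it and using $l_1^*l_2=\kappa$, we replace $\Tr\Pi_iA\,\ol{\Tr\Pi_jA}$ by
\begin{equation}\label{eq:ins}
(l_1^*Ar_1-l_1^*Y\mathsf R_zAr_1)(r_2^*A^*l_2-r_2^*A^*\mathsf R_w^*Y^*l_2)+s\kappa\sum_{a=1}^N(e_a^*\mathsf R_zAr_1)(r_2^*A^*\mathsf R_w^*e_a).
\end{equation}
Each product here has the form $(\beta_1-\mathbf x_1^*\mathsf R_z\mathbf y_1)(\beta_2-\mathbf x_2^*\mathsf R_w^*\mathbf y_2)$, with $\mathbf y_1=Ar_1$ and $\mathbf x_2=Ar_2$.

To average over $X'$ we use the following duality \cite{Gr,MO}. Let $\Xi$ be a square matrix and $Q$ a $2\times2$ matrix, both with i.i.d.\ centered complex Gaussian entries of variance $s$. For deterministic $B_1,\dots,B_4$,
\begin{equation}\label{eq:dual}
\E\prod_{i=1}^2\det(B_i+\Xi)\det(B_{i+2}+\Xi^*)=\E_Q\det\begin{pmatrix}\diag(B_1,B_2)&Q\otimes I\\-Q^*\otimes I&\diag(B_3,B_4)\end{pmatrix}.
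\end{equation}
Let $\bM$ be the matrix on the right for $(B_1,\dots,B_4)=(Y_z,Y_w,Y_z^*,Y_w^*)$. Let $\bG=\bM^{-1}$, with $N\times N$ blocks $\bG_{ij}$, $1\le i,j\le4$. Put $\mathbf U=I_4\otimes U$ and $\mathbf U_\perp=I_4\otimes U_\perp$. The compression $\bM'=\mathbf U_\perp^*\bM\mathbf U_\perp$ satisfies
\[
\det\bM'=\det\bM\,\det(\mathbf U^*\bG\mathbf U),\qquad\mathbf U_\perp\bM'^{-1}\mathbf U_\perp^*=\bG-\bG\mathbf U(\mathbf U^*\bG\mathbf U)^{-1}\mathbf U^*\bG .
\]
Apply \eqref{eq:dual} to $X'$, and differentiate in $B_1$ and $B_4$ in rank-one directions. With the last two identities and the Schur complement formula, this gives
\[
\E\big[|\det X'_z\det X'_w|^2(\beta_1-\mathbf x_1^*\mathsf R_z\mathbf y_1)(\beta_2-\mathbf x_2^*\mathsf R_w^*\mathbf y_2)\big]=\E_Q[\det\bM\cdot\Delta],
\]
where $\Delta$ is the $10\times10$ determinant
\begin{equation}\label{eq:Delta}
\Delta=\det\Big[(\mathbf U,\,e_1\otimes\mathbf x_1,\,e_4\otimes\mathbf x_2)^*\,\bG\,(\mathbf U,\,e_1\otimes\mathbf y_1,\,e_4\otimes\mathbf y_2)-\diag(0,\dots,0,\beta_1,\beta_2)\Big].
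\end{equation}
Let $J=\Delta_0+s\kappa\sum_{a=1}^N\Delta_a$ be the combination of these determinants that corresponds to \eqref{eq:ins}. It is a polynomial of bounded degree in $U,\bar U$, and it has degree at most one in each of $\kappa$ and $\bar\kappa$.

Finally, $c_N\,\dd U$ equals $\pi^{-2}(\pi s)^{-2N}\delta(U^*U-I)$ times Lebesgue measure on $\C^{N\times2}$. We write the delta function as a Fourier integral over $P=P_0+\ii P'$, where $P_0$ is a fixed and $P'$ a variable Hermitian $2\times2$ matrix. The quadratic form $\|YU-UT\|_\HS^2+\sum P_{ij}u_i^*u_j$ has the matrix
\[
\bH=\bH(P)=\begin{pmatrix}Y_z^*Y_z+|\zeta|^2+P_{11}&-\bar\zeta Y_w+P_{12}\\-\zeta Y_w^*+P_{21}&Y_w^*Y_w+P_{22}\end{pmatrix}.
\]
For any choice of $P_0=P_0(T)$ with $\bH(P_0)>0$ we obtain
\begin{equation}\label{eq:formula}
K_t(z,w;Y)=c_*\,s^{-8}d^2\int_{\|T\|_\HS\le R}\dd^2\zeta\int\dd P'\int\dd Q\;e^{\Tr(P-QQ^*)/s}\,\frac{\det\bM}{\det\bH}\,\mathbf E[J].
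\end{equation}
Here $c_*$ is an absolute constant, and $\mathbf E$ is computed by Wick's rule with $\mathbf E[u_iu_j^*]=s\bC_{ij}$, where $\bC:=\bH^{-1}$.

\subsection{Bounds on the weight}
Let $t$ be small with $t\ge N^{-\epsilon}$. Let $\caG$ be the set of matrices $Y$ such that $\|Y\|\le3$ and, for all $|z|\le2R$,
\begin{gather}
Y_z^*Y_z\ge t^4\quad\text{if }|z|\ge1-t/3,\label{eq:G1}\\
\Big|\big\langle\big(Y_z^*Y_z+t^2(1-|z|^2)_+\big)^{-1}\big\rangle-\frac1{t+(|z|^2-1)_+}\Big|\le N^{-1/2}.\label{eq:G2}
\end{gather}
When $t$ is fixed we require in addition that
\begin{equation}\label{eq:G3}
\big|\br{Y_z^{-1}(Y_w^*)^{-1}}-(z\bar w-1+t)^{-1}\big|\le N^{-1/2}\quad\text{for }1-t/3\le|z|,|w|\le2R .
\end{equation}
The set $\caG$ is invariant under conjugation by permutations.

Suppose that $\sqrt NY$ has i.i.d.\ entries with mean zero, $\E Y_{11}^2=0$, variance $1-t$ and bounded moments. Then $Y\in\caG$ with very high probability, provided $\epsilon$ is small. Indeed, by \cite[Theorem 2.1, Corollary 2.3]{EKS}, the Hermitization of $Y_z$ has no eigenvalue at distance $N^{-c}$ or more from the support of its deterministic density. At such distances, the normalized trace of its resolvent is within $N^{-3/4}$ of the deterministic value. For $|z|\ge1-t/3$ the support has a gap of size $\gtrsim t^{3/2}$ around zero \cite[Section 3.1]{CEX}. This gives \eqref{eq:G1} and \eqref{eq:G2}, with Cauchy's formula used inside the gap. The bound \eqref{eq:G3} is \cite[Lemma 5.1]{EJ}. A grid argument makes all bounds simultaneous in $z,w$.

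For $|z|,|w|\le R$ define
\[
h_z(y)=\log\det(Y_z^*Y_z+y)-\frac ys,\qquad y_z=\begin{cases}t^2(1-|z|^2),&|z|\le1,\\c_1(1-|z|^2),&|z|>1,\end{cases}\qquad P_0=\begin{pmatrix}y_z&-\bar\zeta p\\-\zeta\bar p&y_w\end{pmatrix}.
\]
The parameters $c_1\ge0$ and $p\in\C$ are chosen according to three cases:
\begin{itemize}
\item[(I)] $t=N^{-\epsilon}$, and $c_1=p=0$;
\item[(II)] $t$ is fixed, $|w|\le1-\delta$, $c_1>0$ is small, and $p=0$;
\item[(III)] $t$ is fixed, $|z|,|w|>1-\delta$, $c_1>0$ is small, and $p=p(z,w)$ is chosen below.
\end{itemize}
With $\Lambda=\diag(y_z,y_w)$ and $|q|^2=|Q_{12}|^2+|Q_{21}|^2$, put
\[
\caE(Q)=\|QQ^*-\Lambda\|_\HS^2+\|Q^*Q-\Lambda\|_\HS^2+d^2|q|^2,\qquad h_*=h_z(y_z)+h_w(y_w).
\]

\begin{lem}\label{lem:weight}
For $Y\in\caG$ and $\|T\|_\HS\le R$ we have $\bH(P_0)\ge ct^C$, and
\begin{align}
e^{-\Tr QQ^*/s}\det(\bM\bM^*+s)^{1/2}&\lesssim e^{h_*-cN\min(\caE,\sqrt\caE)},\label{eq:ferm}\\
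\big|e^{\Tr P/s}/\det\bH\big|&\le e^{-h_*-\mu N|\zeta|^2}(1+c\|P'\|^2)^{-N/2}.\label{eq:bos}
\end{align}
Here $\mu=0$ in case (I), $\mu=\mu(\delta)>0$ in case (II), and $\mu>0$ is independent of $\delta$ in case (III).
\end{lem}

\begin{proof}
By \eqref{eq:G1}, $H_z:=(Y_z^*Y_z+y_z)^{-1}$ satisfies $c\le H_z\le2t^{-4}$ if $c_1$ is small. By \eqref{eq:G2}, $|h_z'(y_z)|\le\sqrt N$ for $|z|\le1$. For $|z|>1$ we have $h_z'(y_z)\le h_z'(0)+CNt^{-8}|y_z|\le\sqrt N$, again for small $c_1$. The function $h_z$ is concave, with $h_z''\le-cN$ on bounded sets. Hence
\begin{equation}\label{eq:conc}
h_z(y)\le h_z(y_z)+C-cN\min\big((y-y_z)^2,|y-y_z|\big),\qquad y\ge0 .
\end{equation}

The four diagonal blocks of $\bM\bM^*$ are
\[
Y_zY_z^*+(QQ^*)_{11},\quad Y_wY_w^*+(QQ^*)_{22},\quad Y_z^*Y_z+(Q^*Q)_{11},\quad Y_w^*Y_w+(Q^*Q)_{22}.
\]
All other blocks are multiples of the identity. Above the diagonal, the nonzero multiples are $(QQ^*)_{12}$, $(Q^*Q)_{12}$, $(z-w)Q_{12}$ and $(w-z)Q_{21}$. Conjugating $\bM\bM^*+s$ by the inverse square root of its block diagonal part gives $I+E$, where $\Tr E=0$ and $-1\le E\le3$. For such $E$ we have $\log\det(I+E)\le-c\|E\|_\HS^2$. For bounded $Q$, this and \eqref{eq:conc}, applied to the four diagonal blocks, prove \eqref{eq:ferm}. For large $Q$ it suffices to use \eqref{eq:conc} and $\det(I+E)\le1$.

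The Schur complement of the lower right block of $\bH(P_0)$ is $H_z^{-1}+|\zeta|^2\caK$, where
\[
\caK=I-(Y_w+p)H_w(Y_w+p)^*.
\]
If $p=0$, then $\caK=y_w(Y_wY_w^*+y_w)^{-1}\ge cy_w$. This proves \eqref{eq:bos} at $P'=0$ in cases (I) and (II). In case (III),
\[
\caK=-pY_w^{-1}-\bar p(Y_w^*)^{-1}+O(|p|^2+|y_w|).
\]
The resolvent identity, \eqref{eq:G3} and Cauchy's formula in $\bar w$ give
\[
\br{Y_z^{-1}(Y_z^*)^{-1}(Y_w^*)^{-1}}=\frac{-z}{(|z|^2-1+t)(z\bar w-1+t)}+o(1),
\]
which is bounded away from zero. Choose the phase of $p$ opposite to that of the main term. Take $|p|$ to be a small constant, and then $c_1$ and $\delta$ so small that $|y_z|,|y_w|\le|p|^2$. Then $\|\caK\|\le C|p|$ and $\br{H_z\caK}\ge c|p|$. Consequently
\[
\log\det(I+|\zeta|^2H_z\caK)\ge N|\zeta|^2(c|p|-CR^2|p|^2)\ge\mu N|\zeta|^2 .
\]
In all three cases the Schur complement is at least $t^4/4$, so $ct^C\le\bH(P_0)\le C$. At least $N$ eigenvalues of $\bH(P_0)^{-1/2}(P'\otimes I)\bH(P_0)^{-1/2}$ have modulus $\ge c\|P'\|$. This gives \eqref{eq:bos} for all $P'$.
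\end{proof}

We also need a crude bound on $J$ that survives a change of one entry. Let $Y\in\caG$, and evaluate $d^2\det\bM\cdot J$ at $Y+xe_ae_b^*$ with $|x|\le1$ and $\|U\|\le1$. By \eqref{eq:Delta}, it is a combination, with bounded coefficients, of $O(N)$ determinants obtained by bordering $\bM$ with ten rows and columns of bounded norm. The Gram matrix of the first $4N$ rows differs from $\bM\bM^*$ at $x=0$ by a matrix of bounded rank and of norm $O(1+\|Q\|)$. Fischer's inequality gives
\begin{equation}\label{eq:crude}
|d^2\det\bM\cdot J|\le N^C(1+\|Q\|)^C\det(\bM\bM^*+s)^{1/2}\big|_{x=0}
\end{equation}
with an absolute exponent $C$. The left side is the modulus of a polynomial of bounded degree in $U,\bar U,x,\bar x$. So all its coefficients obey \eqref{eq:crude}, and so does its Wick average, with a larger $C$.

\subsection{Reduction to a Gaussian component of fixed size}\label{sec:fixed}
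Let $t=N^{-\epsilon}$. For $|F|\le1$ put $V(Y)=\iint F(z,w)K_t(z,w;Y)\dd^2z\,\dd^2w$. Let $Y\in\caG$ and $|x|\le N^{-1/3}$, and use \eqref{eq:formula} at $Y+xe_ae_b^*$ in case (I). The matrix $\bH$ changes by a matrix of bounded rank and norm $O(|x|)$. Thus $\det\bH$ changes by a factor $1+o(1)$, and each derivative of $\bC$ or $1/\det\bH$ in $x$ or $\bar x$ costs a factor $Ct^{-C}$. By Lemma \ref{lem:weight} and \eqref{eq:crude}, every derivative of order $j$ satisfies
\begin{equation}\label{eq:deriv}
|\partial^jV(Y+xe_ae_b^*)|\le C_jN^Ct^{-Cj},
\end{equation}
where $C$ is absolute.

We now interpolate between the laws of $\chi'$ and $\chi''+\sqrt{2t_0}\,\mathfrak g$ from Lemma \ref{lem:comp} by taking mixtures. The entries of $Y$ stay i.i.d., so $Y\in\caG$ with very high probability throughout. The derivative of $\E V(Y)$ in the mixing parameter is a sum of $N^2$ terms, in each of which the law of one entry is exchanged. Expand in this entry to order $k$, using \eqref{eq:deriv}, and use $|V|\le N^C$ on exceptional events. The total change of $\E V(Y)$ is at most
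\[
C_kN^{C+2}(t^{-C}N^{-1/2})^{k+1}+N^{-2D}\le2N^{-2D},
\]
if $\epsilon$ is below an absolute constant and $k=k(D)$ is large. This holds uniformly in $F$.

After the exchange, the entries of $\sqrt NX$ have the law of $\chi''+\sqrt{2t_0+N^{-\epsilon}}\,\mathfrak g$. The measure \eqref{eq:K}, averaged over $Y$, depends only on the law of $X$. So for the rest of this section we may assume that
\[
t=t_0\text{ is fixed},\qquad\sqrt NY_{ab}\text{ has the law of }\chi''+\sqrt{t_0+N^{-\epsilon}}\,\mathfrak g .
\]
A Gaussian convolution of a compactly supported law satisfies a Poincar\'e inequality whose constant depends only on the support and the variance \cite[Theorem 1.2]{BGMZ}. Hence $Y$ has Poincar\'e constant $O(1/N)$. The same holds for $Y^\Gin$, a Ginibre matrix with entries of variance $(1-t)/N$, and $K^\Gin=\E K_t(\cdot,\cdot\,;Y^\Gin)$.

Fix $0<\varsigma\ll\nu$, and let
\[
\caU=\{(\zeta,P',Q):|\zeta|^2+\|P'\|^2+\caE(Q)\le N^{-1+2\varsigma}\}.
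\]
In cases (II) and (III), define $\mathsf k(z,w)$ by restricting the integral \eqref{eq:formula} to $\caU$, multiplying by $1(Y\in\caG)$ and taking the expectation. For $|z|\le1-\delta<|w|$ put $\mathsf k(z,w)=\ol{\mathsf k(w,z)}$. Define $\mathsf k^\Gin$ in the same way from $Y^\Gin$. By Lemma \ref{lem:weight} and \eqref{eq:crude}, these functions satisfy the $L^1$ bound of Proposition \ref{prop:two}.

\subsection{The cancellation}\label{sec:wick}
Let $Y\in\caG$, with parameters in $\caU$. The diagonal blocks of $\bM\bM^*$ are bounded below and the other blocks are $o(1)$. Hence $\|\bG\|+\|\bC\|\lesssim1$. A \emph{word} is a product of a bounded number of factors taken from $Y,Y^*,A,A^*$ and the blocks of $\bG$ and $\bC$. Put
\[
\mathfrak b=|\kappa|+|\zeta|+\|P'\|,\qquad\Theta=(\mathfrak b^2+1/N)(|q|^2+1/N).
\]

\begin{lem}\label{lem:wick}
The Wick average $\mathbf E[J]$ is a sum of boundedly many terms. Each is a coefficient, independent of $Y$ and $A$, times a product of normalized traces of words, in which $A$ and $A^*$ occur exactly once. If they occur in the same trace, the coefficient is $O(\Theta)$. Otherwise it is $O(1+\mathfrak b^2)$.
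\end{lem}

\begin{proof}
Expand the determinants in $J$ and perform the sum over $a$. Each monomial is a product of forms $u_i^*Wu_j$, where $W$ is a word. The sum over $a$ either joins two entries of $\Delta_a$ into one form, or produces $s\Tr\bG_{14}=t\br{\bG_{14}}$. Wick's rule arranges the forms into cycles, and a cycle of length $j$ gives $t^jN^{1-j}$ times a normalized trace. Thus each term carries a factor $N^{-g}$ with $g\ge0$, where we include the prefactor $s$ unless it has been absorbed into $t\br{\bG_{14}}$.

Call $\bC_{12}$, $\bC_{21}$ and the blocks $\bG_{ij}$ with $i-j$ odd \emph{mixed}. Let $n_G$ be the number of mixed blocks of $\bG$ in a term. Let $n_C$ be the number of mixed blocks of $\bC$ plus the degree in $\kappa,\bar\kappa$. Both numbers are even. For $n_G$, this is because the rows and the columns of \eqref{eq:Delta} carry the same list of block indices. For $n_C$, the definitions of $l_i,r_i$ show that in every monomial of $J$ the number of factors $u_2,u_2^*,\kappa,\bar\kappa$ is even.

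Let $\Sigma=\diag(1,-1,1,-1)\otimes I$. The identity $[\Sigma,\bG]=-\bG[\Sigma,\bM]\bG$ writes each mixed block of $\bG$ as a combination of words with coefficients $O(|q|)$. In the same way, each mixed block of $\bC$ is a combination of words with coefficients $O(|\zeta|+\|P'\|)$. We make this substitution once for each mixed block. The degree in $\kappa,\bar\kappa$ is at most two, so all coefficients are $O(1+\mathfrak b^2)$. Moreover, the coefficient is $O(\Theta)$ as soon as
\begin{equation}\label{eq:count}
n_C,n_G\ge2,\qquad\text{or}\qquad g\ge1\text{ and }n_C+n_G\ge2,\qquad\text{or}\qquad g\ge2 .
\end{equation}
We verify \eqref{eq:count} when $A$ and $A^*$ lie in the same trace. Recall that they always appear as $Au_1$ and $r_2^*A^*=(u_2^*-\bar\kappa u_1^*)A^*$.

\emph{Case 1: the term comes from $s\kappa\sum_a\Delta_a$.} The factor $\kappa$ forces $n_C\ge2$. Either $g\ge1$, or $\br{\bG_{14}}$ is present and $n_G\ge2$.

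\emph{Case 2: the term comes from $\Delta_0$, and $A,A^*$ lie in the same form.} This form comes from the entry $r_2^*A^*\bG_{41}Au_1$, so $n_G\ge2$. If $g=0$, the form is contracted with itself. This produces $\bar\kappa$ or $\bC_{12}$, so $n_C\ge2$.

\emph{Case 3: the term comes from $\Delta_0$, and $A,A^*$ lie in different forms of one cycle.} Then $g\ge1$. If $g=1$, the cycle consists of these two forms alone. The vector $u_1$ in $Au_1$ is then contracted with $r_2^*$, and again $n_C\ge2$.
\end{proof}

The terms with $A$ and $A^*$ in different traces are small because $A$ is traceless. For a word $W$ without $A,A^*$, and for fixed parameters in $\caU$, we claim that
\begin{equation}\label{eq:traceless}
\E\big[1(Y\in\caG)\,|\Tr WA|^2\big]\lesssim1 .
\end{equation}
By the resolvent identity, $\Tr WA$ is $C\sqrt N$-Lipschitz on $\caG$ in the Hilbert--Schmidt norm. The Poincar\'e inequality, applied to a Lipschitz extension, bounds its variance by a constant. The matrix $\E[1(Y\in\caG)W]$ is bounded and commutes with all permutations. It is therefore a bounded combination of $I$ and $N^{-1}\mathbf 1\mathbf 1^*$, and its trace against $A$ is $O(1)$. This proves \eqref{eq:traceless}.

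These terms thus have expected modulus $O((1+\mathfrak b^2)N^{-2})$, and altogether $\E[1(Y\in\caG)|\mathbf E[J]|]\lesssim\Theta$. Note that $d^2(\mathfrak b^2+1/N)\lesssim|\zeta|^2+\|P'\|^2+1/N$. Integrating over the six real variables $\zeta,P'$ with Lemma \ref{lem:weight}, we arrive at
\begin{equation}\label{eq:Qint}
|\mathsf k(z,w)|\lesssim N^4\int_{\caE(Q)\le N^{-1+2\varsigma}}(|q|^2+1/N)\,e^{-cN\caE(Q)}\,\dd Q .
\end{equation}
In case (III) the constants do not depend on $\delta$.

\subsection{Proof of \eqref{eq:bulk} and \eqref{eq:edge}}
The function $\caE$ is unchanged when the rows of $Q$ are multiplied by phases. So we may take $Q_{11}=q_1\ge0$ and $Q_{22}=q_2\ge0$. With $q_\pm=Q_{12}\pm\ol{Q_{21}}$, the measure $\dd Q$ becomes a constant times $q_1q_2\,\dd q_1\dd q_2\,\dd^2q_+\dd^2q_-$. The sum and the difference of $(Q^*Q)_{12}$ and $(QQ^*)_{12}$ are $(q_1\pm q_2)q_\pm$. Hence
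\begin{equation}\label{eq:Elow}
\caE\gtrsim(q_1^2+|Q_{12}|^2-y_z)^2+(q_2^2+|Q_{21}|^2-y_w)^2+(q_1+q_2)^2|q_+|^2+(q_1-q_2)^2|q_-|^2+d^2|q|^2 .
\end{equation}

In case (II), $y_w$ is bounded below. We claim that, over the domain in \eqref{eq:Qint},
\begin{equation}\label{eq:Qbulk}
\int|q|^{2j}e^{-cN\caE}\,\dd Q\le C_\delta N^{-2}(1+Nd^2)^{-1-j},\qquad j=0,1 .
\end{equation}
Where $|q|^2\le y_w/4$, we have $q_2^2\ge y_w/2$. By \eqref{eq:Elow}, the integrals over $q_1^2,q_2^2$ then give $1/N$. The variables $q_+$ and $q_-$ have Gaussian weights with variances $O(1/N)$ and $O((1+Nd^2)^{-1})$. Where $|q|^2>y_w/4$, we gain a factor $e^{-cy_wNd^2/4}$ and use $\int e^{-cN\|QQ^*-\Lambda\|_\HS^2}\dd Q\lesssim N^{-2}$. This last bound holds because $Q\mapsto QQ^*$ maps Lebesgue measure to a multiple of Lebesgue measure on positive matrices. We have proved \eqref{eq:Qbulk}, and \eqref{eq:bulk} follows from \eqref{eq:Qint}.

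In case (III), $\|Q\|\lesssim\sqrt\delta$ on the domain of integration, and $d^2(|q|^2+1/N)e^{-cN\caE}\lesssim N^{-1}e^{-cN\caE/2}$. We integrate over $z$ and $w$ first. The map $|z|\mapsto y_z$ is bi-Lipschitz on $[1/2,R]$, so the two radial integrals give $1/N$. The angular integrals give $(1+\sqrt N|q_-|)^{-1}$. Therefore the left side of \eqref{eq:edge} is at most
\[
CN^2\int_{\|Q\|\lesssim\sqrt\delta}\frac{e^{-cN(q_1+q_2)^2|q_+|^2-cN(q_1-q_2)^2|q_-|^2}}{1+\sqrt N|q_-|}\,q_1q_2\,\dd q_1\dd q_2\,\dd^2q_+\dd^2q_- .
\]
The $q_+$ integral, multiplied by $q_1q_2$, is $O(1/N)$. The integral over $q_1-q_2$ gives another factor $(1+\sqrt N|q_-|)^{-1}$, and the one over $q_1+q_2$ gives $\sqrt\delta$. What remains is
\[
CN\sqrt\delta\int_{|q_-|\lesssim1}(1+\sqrt N|q_-|)^{-2}\,\dd^2q_-\lesssim\sqrt\delta\log N .
\]
This proves \eqref{eq:edge}.

\subsection{Proof of \eqref{eq:univ}}\label{sec:univ}
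Let $|w|\le1-\delta$ and $|z|\le1-\delta/2$, and suppose that $\theta:=(Nd^2)^{-1/2}\le N^{-\nu}$. Every point of $\caU$ is within $CN^\varsigma\theta$ of a reference point at which $\zeta=0$, $P=\Lambda$, and $Q$ is diagonal with $QQ^*=\Lambda$. On the segment between the two points, $\bG$ and $\bC$ are bounded for \emph{every} $Y$, because $\Lambda\ge c$.

For every word $W$, uniformly over these parameters,
\begin{equation}\label{eq:words}
\br{W(Y)}-\br{W(Y^\Gin)}\prec1/N .
\end{equation}
Indeed, $\br W$ is $CN^{-1/2}$-Lipschitz on $\{\|Y\|\le3\}$, so by the Poincar\'e inequality both traces are within $O_\prec(1/N)$ of their means. We compare the means by interpolation as in Section \ref{sec:fixed}, now with two matching moments. All derivatives of $\br W$ in an entry are $O(1/N)$, up to powers of $\|Y\|$, so the terms of order four contribute $O(1/N)$. A third derivative in the entry $(a,b)$ is $1/N$ times a sum of products of three entries of words. In each product, at least one entry has position $(a,b)$ or $(b,a)$. Since $\sum_{a,b}|W_{ab}|\le N^{3/2}\|W\|$, these terms also contribute $O(1/N)$. A grid argument gives uniformity in the parameters.

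At the reference point $\det\bM=\det\bH$ for every $Y$. The derivatives of $\log(\det\bM/\det\bH)$ in $\zeta,P,Q$ are $N$ times combinations of normalized traces of words. Integrating \eqref{eq:words} along the segment, we find that the values of $\det\bM/\det\bH$ for $Y$ and $Y^\Gin$ agree up to a factor $1+O_\prec(N^\varsigma\theta)$.

Now consider the terms of Lemma \ref{lem:wick}. Those with $A,A^*$ in one trace change by $O_\prec(\Theta/N)$ when $Y$ is replaced by $Y^\Gin$. By the computation that led to \eqref{eq:bulk}, they contribute $O(N^{2\varsigma}\theta d^{-4})$ to $\mathsf k-\mathsf k^\Gin$. The other terms obey \eqref{eq:Qint} with $|q|^2$ omitted, so by \eqref{eq:Qbulk} they contribute $O(d^{-2})$. For $d\le N^{-\nu}$ this proves \eqref{eq:univ}, and the proof of Proposition \ref{prop:two} is complete.\qed

\subsection{Proof of Theorem \ref{thm:CM}}
By Lemma \ref{lem:comp}(1), the modulus of the difference between $\rho$ and the density of $\chi'+N^{-\epsilon/2}\mathfrak g$ is at most $CN^{-D'}$ times a bounded probability density, with $D'$ as large as we wish. Exchange the entries one at a time, and use \eqref{eq:Wegner} together with $|\caO_{ij}|\le\|\Pi_i\|\|\Pi_j\|$. This shows that we may replace $X$ by the matrix \eqref{eq:BM}.

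Next let $A$ run over an orthogonal basis of $M_N(\C)$ consisting of unitary matrices, such as the products of powers of the clock and shift matrices. The average of $\Tr\Pi_iA\,\ol{\Tr\Pi_jA}$ over this basis is $\caO_{ij}/N$. The average of $\br{WA}\br{W'A^*}$ is $N^{-2}\br{WW'}$. So after averaging, \emph{every} term in Lemma \ref{lem:wick} has coefficient $O(\Theta)$. We then do not need \eqref{eq:traceless}, the only step in this section that used $\Tr A=0$. The argument of Section \ref{sec:univ} bounds the averaged difference $\mathsf k-\mathsf k^\Gin$ by $CN^{2\varsigma}\theta d^{-4}\le N^{-\nu/2}d^{-4}$ for all $d\ge N^{-1/2+\nu}$. This proves the theorem.\qed

\section{Proof of Proposition \ref{prop:mart}}\label{sec:mart}

We return to the process \eqref{eq:BM}. For $\tau\in[\tau_1,\tau_0]$, write $Y$ for the matrix $X_{t-\tau}$. Its entries are i.i.d.\ with variance $v/N$, where $v=1-\tau$. Put $s=\tau/N$ and $n=N\tau\ge N^\epsilon$. By \eqref{eq:CP},
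\begin{equation}\label{eq:M}
\mathcal M(f,A):=\E[L(f,A)\,|\,\mathcal F_{t-\tau}]=\frac1\pi\int\db f_N(z)\,\Phi_z^A(Y)\,\dd^2z,\qquad\Phi_z^A(Y):=\E_Z\Tr(Y_z+\sqrt\tau Z)^{-1}A .
\end{equation}
Only points $z$ in a fixed compact subset of $\bbD$ occur, and $\|\db f_N\|_2\lesssim1$. By \eqref{eq:Wegner} and Gaussian integration by parts, $\Phi_z^A$ and its gradient are bounded by $N^C$ for all $Y$. We may therefore ignore events of very small probability.

Let $\partial_{ab},\db_{ab}$ be the Wirtinger derivatives in $Y_{ab}$, let $\nabla$ denote the collection of all of them, and put
\[
\Gamma(F,F'):=\frac1N\sum_{a,b}\big(\partial_{ab}F\,\ol{\partial_{ab}F'}+\db_{ab}F\,\ol{\db_{ab}F'}\big).
\]
By It\^o's formula, the bracket $[\mathcal M,\ol{\mathcal M'}]$ of two martingales \eqref{eq:M} grows at rate $\Gamma(\mathcal M,\mathcal M')$, and $[\mathcal M,\mathcal M']$ grows at rate $\Gamma(\mathcal M,\ol{\mathcal M'})$. Write $\mathcal M_i=\mathcal M(f_i,A_i)$. We will show that, in $L^1$ and uniformly in $\tau\in[\tau_1,\tau_0]$,
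\begin{equation}\label{eq:QV}
\tau\,\Gamma(\mathcal M_i,\mathcal M_j)-\frac{\br{A_iA_j^*}\caV(f_i,f_j)}{1-2\alpha}\to0,\qquad\tau\,\Gamma(\mathcal M_i,\ol{\mathcal M_j})\to0 .
\end{equation}
Since $\int_{\tau_1}^{\tau_0}\dd\tau/\tau=(1-2\alpha-2\epsilon)\log N$, the proposition then follows from the CLT for continuous martingales.

\subsection{A formula for the averaged resolvent}
Define
\[
h_z(y)=\log\det(Y_z^*Y_z+y)-y/s,\qquad g_z^A(y)=\Tr(Y_z^*Y_z+y)^{-1}Y_z^*A .
\]

\begin{lem}\label{lem:one}
For every $Y$ and every $y_0>0$,
\begin{equation}\label{eq:one}
\Phi_z^A(Y)=g_z^A(y_0)+\int_0^\infty\dd y\int_{y_0+\ii\R}\frac{\dd x}{2\pi\ii}\;e^{h_z(y)-h_z(x)}\,\frac{g_z^A(y)-g_z^A(x)}{(x-y)^2}.
\end{equation}
\end{lem}

\begin{proof}
By continuity we may assume that the eigenvalues $\lambda_i$ of $Y_z^*Y_z$ are positive and distinct. Let $S=(Y_z+\sqrt\tau Z)^*(Y_z+\sqrt\tau Z)$, and let $p_s(\lambda,\cdot)$ be the density of $|\sqrt\lambda+\sqrt s\,\mathfrak g|^2$. The eigenvalues $x_j$ of $S$ have joint density proportional to $\prod_{i<j}(x_j-x_i)\det[p_s(\lambda_i,x_j)]$; see \cite{KO}. This is a biorthogonal ensemble, so its one-point function is $\sum_ip_s(\lambda_i,x)\tilde\ell_i(x)$. Here $\tilde\ell_i$ is the polynomial with $\int p_s(\lambda,x)\tilde\ell_i(x)\dd x=\ell_i(\lambda)$, and the $\ell_i$ are the Lagrange polynomials for the nodes $\lambda_j$. The backward heat flow on $\C$ maps $|u|^{2j}$ to a polynomial with constant term $(-s)^jj!$. Hence the one-point function at zero equals
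\begin{equation}\label{eq:dens}
\frac1{s^2}\sum_i\int_0^\infty\ell_i(-y)\,e^{-(y+\lambda_i)/s}\,\dd y .
\end{equation}

The heat equation gives $\partial_s\E\log\det(S+u)=\E\,u(\Tr(S+u)^{-1})^2$ for $u>0$. As $u\downarrow0$ the right side tends to \eqref{eq:dens}, since pairs of distinct eigenvalues contribute $O(u\log^2u)$. Integrating in $s$, we get
\[
\E\log\det S=h_z(0)+\int_0^\infty\sum_i\frac{\ell_i(-y)e^{-(y+\lambda_i)/s}}{y+\lambda_i}\,\dd y=h_z(0)+\int_0^\infty\dd y\oint\frac{\dd x}{2\pi\ii}\frac{e^{h_z(y)-h_z(x)}}{(x-y)^2},
\]
where the contour encloses the points $-\lambda_i$ but not $y$. Move it to the line $y_0+\ii\R$. For $y<y_0$ this crosses a pole with residue $-h_z'(y)$. The integral of $(x-y)^{-2}$ over the line vanishes, so
\[
\E\log\det S=h_z(y_0)+\int_0^\infty\dd y\int_{y_0+\ii\R}\frac{\dd x}{2\pi\ii}\,\frac{e^{h_z(y)-h_z(x)}-1(y\le2y_0)}{(x-y)^2}.
\]
This integral converges absolutely. The holomorphic derivative in $Y$ in the direction $A$ gives \eqref{eq:one}.
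\end{proof}

\subsection{Resolvent estimates}
Let
\[
G_z=\begin{pmatrix}-\ii\eta&Y_z\\Y_z^*&-\ii\eta\end{pmatrix}^{-1},\qquad E_1=\begin{pmatrix}I&0\\0&0\end{pmatrix},\qquad E_2=\begin{pmatrix}0&0\\0&I\end{pmatrix}.
\]
We denote the $N\times N$ blocks of $G_z$ by $G_z^{kl}$, so that $g_z^A(\eta^2)=\Tr G_z^{21}A$. Let $\caS[B]=\br{B^{22}}E_1+\br{B^{11}}E_2$, and let $M_z$ be the solution with positive imaginary part of
\[
-M_z^{-1}=\ii\eta+\begin{pmatrix}0&z\\\bar z&0\end{pmatrix}+v\caS[M_z].
\]
Define $G_w,M_w$ in the same way with a parameter $\eta'$. For $E\in\{E_1,E_2\}$ let $M_E$ solve $M_E=M_z(E+v\caS[M_E])M_w$. All blocks of $M_z$ and $M_E$ are multiples of the identity. We use the following local laws.

\begin{lem}[{\cite{AEK}, \cite[Section 3]{CEX}; see also \cite{CESmeso,CEK}}]\label{lem:ll}
Let $z/\sqrt v$ and $w/\sqrt v$ lie in a compact subset of $\bbD$. Let $\eta,\eta'\in[N^{-1+\epsilon/2},1]$ be comparable, and put $\gamma=|z-w|^2+\eta$. There is $c>0$ such that, for $E,E'\in\{E_1,E_2\}$,
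\begin{gather*}
\max_{a,b}|(G_z-M_z)_{ab}|\prec(N\eta)^{-1/2},\qquad\br{G_z-M_z}\prec(N\eta)^{-1},\\
\|M_E\|\lesssim\gamma^{-1},\qquad\br{(G_zEG_w-M_E)E'}\prec(N\eta)^{-c}\gamma^{-1}.
\end{gather*}
\end{lem}

From now on $\eta$ and $\eta'$ are comparable to $\tau$, and $\gamma=|z-w|^2+\tau$. We first deduce the entrywise bound
\begin{equation}\label{eq:entry}
\max_{a,b}|(G_zEG_w-M_E)_{ab}|\prec n^{-c}(\tau\gamma)^{-1/2}.
\end{equation}
Let $\mathcal I=\{a,b,N+a,N+b\}$. Let $G_z'$ be the resolvent of the minor with these indices removed, and let $\mathsf W$ be the $\mathcal I\times\mathcal I^c$ block of the Hermitization. This block does not depend on $z$ and is independent of the minor. By the Schur complement formula,
\[
(G_zEG_w)_{\mathcal{II}}=(G_z)_{\mathcal{II}}\,(E_{\mathcal{II}}+\mathsf WB\mathsf W^*)\,(G_w)_{\mathcal{II}},\qquad B:=G'_zEG'_w .
\]
The large deviation bound for quadratic forms gives $\mathsf WB\mathsf W^*=v\caS[B]_{\mathcal{II}}+O_\prec(N^{-1}\|B\|_\HS)$. By the Ward identity and Lemma \ref{lem:ll} for the minor, $\|B\|_\HS^2=|\Tr BE|/(\eta\eta')\prec N/(\tau^2\gamma)$. Using Lemma \ref{lem:ll} for the remaining factors and the equation for $M_E$, we obtain \eqref{eq:entry}.

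The law of $Y$ is invariant under conjugation by permutations. We may therefore conjugate all the matrices $A_i$ by one independent uniform permutation $\pi$. The next lemma turns entrywise bounds into bounds on traces.

\begin{lem}\label{lem:perm}
Let $p\le4$, and let $A_1,\dots,A_p$ satisfy \eqref{eq:Ared}. For any array $\Psi$ indexed by $a_1,b_1,\dots,a_p,b_p$,
\[
\Big|\E_\pi\sum_{\mathbf a,\mathbf b}\Psi(\mathbf a,\mathbf b)\prod_{j=1}^p(A_j)_{\pi(a_j)\pi(b_j)}\Big|\lesssim N^{p/2}\max|\Psi| .
\]
\end{lem}

\begin{proof}
Group the index tuples by their pattern of equalities. Each pattern contributes at most $\max|\Psi|$ times the modulus of the sum of $\prod_j(A_j)_{a_jb_j}$ over all tuples with that pattern. By inclusion and exclusion, it suffices to bound the unrestricted sums attached to directed multigraphs with $p$ edges. By \eqref{eq:Ared}, such a sum vanishes if a vertex has degree one or a component is a single loop. Otherwise there are at most $p/2$ components.

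By \cite{MS}, a connected graph contributes $O(N^{\max(1,l/2)})$, where $l$ is the number of leaves in its tree of two-edge-connected components. Here every leaf contains an edge, so $l\ge3$ would require at least six edges. Each component therefore contributes $O(N)$.
\end{proof}

Let $A,B$ satisfy \eqref{eq:Ared}, and write $g_z^A=g_z^A(\eta^2)$, $g_w^B=g_w^B(\eta'^2)$, and similarly $h_z,h_w$. We have $\partial_{ab}g_z^A=-(G_z^{21}AG_z^{21})_{ba}$ and $\db_{ab}g_z^A=-(G_z^{11}AG_z^{22})_{ab}$. Hence
\begin{equation}\label{eq:Gam}
\begin{split}
\Gamma(g_z^A,g_w^B)&=\br{A(G_z^{21}G_w^{12})B^*(G_w^{12}G_z^{21})}+\br{A(G_z^{22}G_w^{22})B^*(G_w^{11}G_z^{11})},\\
\Gamma(g_z^A,\ol{g_w^B})&=\br{A(G_z^{21}G_w^{11})B(G_w^{22}G_z^{21})}+\br{B(G_w^{21}G_z^{11})A(G_z^{22}G_w^{21})}.
\end{split}
\end{equation}
Each product in parentheses is a block of a matrix estimated in \eqref{eq:entry}. Split it into its deterministic scalar value and the remainder, and apply Lemma \ref{lem:perm} with $p=4$ to the second moments of the terms that contain a remainder. It follows that all these products may be replaced by their scalar values, with an error of $L^2$ norm
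\begin{equation}\label{eq:err}
\prec n^{-c}(\tau\gamma)^{-1}.
\end{equation}
We also have
\begin{equation}\label{eq:apriori}
\E|\Gamma(g_z^A,g_w^B)|\prec(\tau\gamma)^{-1},\qquad\E|g_z^A|^2\prec\tau^{-1},\qquad\Gamma(h_z,h_w)=\br{G_z^{21}G_w^{12}}+\br{G_z^{12}G_w^{21}}\prec\gamma^{-1}.
\end{equation}
The first bound follows from \eqref{eq:err} and $\|M_E\|\lesssim1/\gamma$. The second is Lemma \ref{lem:perm} with $p=2$, applied to $G_z-M_z$. The third is Lemma \ref{lem:ll}. Finally, by the Schur test,
\begin{equation}\label{eq:Schurtest}
\iint\frac{|\varphi(z)||\varphi'(w)|}{\tau\gamma}\,\dd^2z\,\dd^2w\lesssim\frac{\log N}\tau\|\varphi\|_2\|\varphi'\|_2
\end{equation}
for $\varphi,\varphi'$ supported in $\bbD$. So any kernel of size \eqref{eq:err} is negligible in \eqref{eq:QV}.

\subsection{Proof of \eqref{eq:QV}}
Put $\varrho_z=(1-|z|^2)^{1/2}$, and take $\eta=\tau\varrho_z$ and $y_0=\eta^2$ in Lemma \ref{lem:one}. For this choice
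\begin{equation}\label{eq:Mz}
M_z=\begin{pmatrix}\ii\varrho_z&-z\\-\bar z&\ii\varrho_z\end{pmatrix}.
\end{equation}

We first show that the double integral in \eqref{eq:one} is negligible. By Lemma \ref{lem:ll} and \eqref{eq:Mz}, $y_0h_z'(y_0)\prec1$. Also, with very high probability, at least $cn$ of the $\lambda_i$ are below $Cy_0$. For $y=y_0(1+a)$ and $x=y_0(1+\ii b)$, concavity of $h_z$ then gives
\begin{equation}\label{eq:saddle}
\re\big(h_z(y)-h_z(x)\big)\le C-cn\big(\min(a^2,|a|)+\log(1+cb^2)\big).
\end{equation}
Take the gradient of \eqref{eq:one}, and let $\omega=n^{-1/4}$. By \eqref{eq:saddle}, the region $\max(|a|,|b|)>\omega$ contributes $O(N^{-D})$ for every $D$. Near $y=0$ we use here that the factors multiplying the exponential are at most $N^C/(\lambda_{\min}+y)$, and that $e^{h_z(y)}/(\lambda_{\min}+y)\le e^{1+h_z(y+s)}/s$.

In the remaining region, interpolate at the real nodes $y_j=y_0(1+j\omega)$, $0\le j\le l$, with $l$ a large constant. Each function $F\in\{g_z^A,\nabla g_z^A,\nabla h_z\}$ is analytic and bounded by $N^C$ in $|y-y_0|\le y_0/2$. Lagrange interpolation therefore gives
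\[
\frac{F(y)-F(x)}{y-x}=\frac1{\omega y_0}\sum_{j=0}^lc_j(x,y)F(y_j)+O(N^{-D}),\qquad|c_j|\lesssim1 .
\]
By \eqref{eq:saddle}, the integral of $|e^{h_z(y)-h_z(x)}|$ is $O(y_0^2/n)$, and with the additional factor $|x-y|^{-1}$ it is $O(y_0/\sqrt n)$. We conclude that, with very high probability,
\begin{equation}\label{eq:grad}
\nabla\Phi_z^A=\nabla g_z^A(y_0)+\sum_jb_j\nabla g_z^A(y_j)+\sum_{j,j'}b_{jj'}\,g_z^A(y_j)\,\nabla h_z(y_{j'})+O(N^{-D}),
\end{equation}
where $b_j$ and $b_{jj'}$ are random scalars of size $O(n^{-1/4})$. Integrate either sum in \eqref{eq:grad} against $\db f_N$. By \eqref{eq:apriori} and \eqref{eq:Schurtest}, the expected squared norm of the result, in the inner product that defines $\Gamma$, is $\prec n^{-1/2}/\tau$. By the Cauchy--Schwarz inequality, it thus suffices to prove \eqref{eq:QV} with $\Phi_z^A$ replaced by $g_z^A(y_0)$.

It remains to compute the scalar values in \eqref{eq:Gam}, with $\eta'=\tau\varrho_w$. Put
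\[
\mathfrak D=|1-vz\bar w|^2-v^2\varrho_z^2\varrho_w^2=v|z-w|^2+\tau^2+v\tau(\varrho_z^2+\varrho_w^2).
\]
Solving the linear equation for $M_{E_1}$ with \eqref{eq:Mz} gives
\[
M_{E_1}^{11}=-\frac{\varrho_z\varrho_w}{\mathfrak D},\qquad1+vM_{E_1}^{22}=\frac{1-vz\bar w}{\mathfrak D},\qquad M_{E_1}^{21}=-\frac{\ii\varrho_w(\bar z-v\bar w)}{\mathfrak D}=O(\gamma^{-1/2}).
\]
The formulas for $M_{E_2}$ follow by exchanging the block indices and conjugating $z$ and $w$. Up to the error \eqref{eq:err}, we therefore have
\[
\Gamma(g_z^A,g_w^B)=\br{AB^*}\frac{2\varrho_z^4}{(|z-w|^2+2\tau\varrho_z^2)^2}+O(\gamma^{-3/2}),\qquad\Gamma(g_z^A,\ol{g_w^B})=O(\gamma^{-3/2}).
\]
The $O(\gamma^{-3/2})$ terms are negligible, because $\tau\int\gamma^{-3/2}\dd^2w\lesssim\sqrt\tau$. The main kernel, multiplied by $\tau/\pi^2$, has mass
\[
\frac\tau{\pi^2}\int_\C\frac{2\varrho_z^4\,\dd^2w}{(|z-w|^2+2\tau\varrho_z^2)^2}=\frac{1-|z|^2}\pi .
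\]
It is concentrated on the scale $\sqrt\tau\le N^{-\alpha-\epsilon/2}$, which is smaller than the scale of the test functions. Hence
\[
\tau\,\Gamma(\mathcal M_i,\mathcal M_j)=\frac{\br{A_iA_j^*}}\pi\int(1-|z|^2)\,\db(f_i)_N\,\ol{\db(f_j)_N}\,\dd^2z+o(1),\qquad\tau\,\Gamma(\mathcal M_i,\ol{\mathcal M_j})=o(1)
\]
in $L^1$, uniformly in $\tau$. This is \eqref{eq:QV}, and the proof of Proposition \ref{prop:mart} is complete.\qed

\end{document}
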